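\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Dom}{\mathcal O}
\newcommand{\Hf}{\mathcal H}
\newcommand{\X}{\mathbb X}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\dd}{\mathrm d}
\newcommand{\rs}{\rho_{\rm s}}
\newcommand{\re}{\rho^{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathsf g}
\newcommand{\pl}{\preccurlyeq}

\begin{document}

\title[Small sinking regions in horizontal convection]{Small sinking regions and sharp dissipation\\ for stochastic horizontal convection}
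\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that three-dimensional horizontal convection at infinite Prandtl number fills the basin with the densest surface water as the Rayleigh number $\Ra$ tends to infinity. The result holds for every stationary measure under a nondegenerate noise whose amplitude may be as small as $\exp(-\Ra^c)$. Only a vanishing part of the surface is then dense enough to feed the abyss, which answers in this model the question of Stommel on the smallness of sinking regions. We also obtain the exact asymptotics of the viscous dissipation: the inequality of Paparella and Young becomes an equality in the limit. The main difficulty is to exclude statically unstable boundary layers when only averaged energy bounds are available. We do so by comparing the number of unstable modes with the metric entropy of the trajectories that respect these bounds.
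\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study horizontal convection at infinite Prandtl number, with a weak additive noise, on $\Dom=\T^2\times(0,1)$:
\begin{equation}\label{eq:HC}
\left\{
\begin{aligned}
\dd\rho+(u\cdot\nabla\rho-\Delta\rho)\,\dd t&=\eps\,\dd W,\\
-\Delta u+\nabla p&=\Ra\,\rho\,e_z,\\
\nabla\cdot u&=0 .
\end{aligned}\right.
\end{equation}
Here $x\in\T^2=\R^2/\mathbb Z^2$ is the horizontal position and $z$ is the \emph{depth}, so gravity points along $e_z$. The unknowns are the density anomaly $\rho$, the velocity $u=(u_h,w)$ and the pressure $p$. The boundary conditions are
\begin{equation}\label{eq:BC}
u|_{z=0}=u|_{z=1}=0,\qquad \rho|_{z=0}=\rs,\qquad \partial_z\rho|_{z=1}=0,
\end{equation}
for a given $\rs\in C^\infty(\T^2)$. We put $\rho_+=\max\rs$ and $\rho_-=\min\rs$. Thus the fluid is heated and cooled only through its upper surface.

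Horizontal convection is the basic model for the buoyancy-driven overturning of the ocean; see \cite{R65} and the review \cite{HG08}. Infinite Prandtl number idealises Rossby's experiments with viscous liquids, and is the regime relevant to glass furnaces \cite{CHL08}.

The circulation is very asymmetric. Stommel \cite{S62} asked why deep water is formed over such a small part of the ocean surface. The customary answer is a \emph{filling principle}: as the diffusivity tends to zero, that is, as $\Ra\to\infty$, the basin fills with the densest water available, so that only the neighbourhood of the densest point can supply the abyss. Compare the cold stagnant pool of Munk and Wunsch \cite{MW98}. Many ocean models enforce static stability by a convective adjustment rule. To our knowledge, the filling principle has not been derived from the equations of motion. Our main result does this for \eqref{eq:HC}.

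\begin{theorem}[Filling of the basin -- Informal statement]\label{t:intro}
Let the noise be nondegenerate, and let its amplitude $\eps$ tend to zero no faster than $\exp(-\Ra^c)$. Then, in every statistically stationary state and as $\Ra\to\infty$:
\begin{enumerate}[{\rm(1)}]
\item the density converges in $L^1(\Dom)$ to the constant $\rho_+$;
\item the part of the surface that is at least as dense as the basin shrinks to the set $\{\rs=\rho_+\}$;
\item the viscous dissipation satisfies $\Ra^{-1}\,\E\int_\Dom|\nabla u|^2\to\rho_+-\int_{\T^2}\rs$.
\end{enumerate}
\end{theorem}

The precise statements, with polynomial rates, are Theorem \ref{t:main} and Corollary \ref{c:sinking}. For a discussion of what is not covered, see Subsection \ref{ss:future}.

\subsection{Background and contribution}
The closest rigorous result is due to Paparella and Young \cite{PY02}. They showed that the mean dissipation equals $\Ra$ times the difference between the mean densities at the bottom and at the surface. With the maximum principle, this gives for $\eps=0$ the bound
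\begin{equation}\label{eq:PY}
\Big\langle\int_\Dom|\nabla u|^2\Big\rangle\le \Ra\Big(\rho_+-\int_{\T^2}\rs\Big),
\end{equation}
where the brackets denote the long-time average. Upper bounds of order $\Ra^{1/3}$ for the heat transport, valid at all Prandtl numbers, were obtained in \cite{SKB04,RBLY20}. None of these results forces the abyss to be dense. Theorem \ref{t:intro} supplies the missing lower bound and shows that \eqref{eq:PY} is asymptotically attained, including its constant.

Computations leave the question undecided. In a simulation at Prandtl number one and Rayleigh number $6.4\cdot10^{10}$ with sinusoidal $\rs$, the bottom density is about $0.83\rho_+$ \cite{RCLY20}. In the ocean model of \cite{MS99}, the deep water becomes lighter when convective mixing is made less efficient. At infinite Prandtl number, steady two-dimensional flows were described numerically and by formal asymptotics in \cite{CHL08,D10}. Randomly forced convection at infinite Prandtl number has been studied in the Rayleigh--B\'enard geometry; see \cite{FGR19}, and \cite{FP26} for a lower bound on the Nusselt number.

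Let $\delta=\Ra^{-1/5}$ be Rossby's boundary-layer thickness. Our proof has three ingredients:
\begin{enumerate}
\item\label{i:1} Stationary balances, which locate the problem in a surface layer of thickness about $\delta$.
\item\label{i:2} About $\delta^{-2}$ unstable modes for every state in which this layer is top-heavy.
\item\label{i:3} A proof that a noisy trajectory cannot start at such a state and stay within the bounds of \eqref{i:1}.
\end{enumerate}

\eqref{i:1}: We need a bound on $\E\|\nabla\rho\|_{L^2}^2$ with Rossby's exponent $1/5$, up to an arbitrarily small loss. We derive it with a background profile in the manner of \cite{DC96}. We also use the positivity of suitably weighted buoyancy fluxes, an idea that goes back to \cite{DOR06}.

\eqref{i:2}: Up to small terms, the linearised dynamics of the velocity is generated by minus the Hessian of the pressure. This is a symmetric form, so unstable directions can be produced by test functions.

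\eqref{i:3}: This is the main step. It is classical that noise drives trajectories away from unstable equilibria \cite{P90}. Here, however, there is no equilibrium to linearise around. The bounds of \eqref{i:1} allow plumes of size $\delta$ that evolve as fast as the instability and could in principle cancel the effect of the noise. We show that they carry too little entropy to cancel it in all $\delta^{-2}$ directions. The argument iterates a covering, as in dimension estimates for attractors \cite{MP76}. Each step combines the dual Sudakov inequality \cite{PT86} with an energy identity of Agmon--Nirenberg type \cite{AN63}.

\subsection{Future challenges}\label{ss:future}
\begin{itemize}
\item \emph{Finite Prandtl number.} We treat only the Stokes system with no-slip walls, and without rotation. With inertia at fixed Prandtl number, the bound with exponent $1/5$ is not available to us.
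\item \emph{No noise.} We make no claim for $\eps=0$. Unstable steady states with a lighter interior are not excluded.
\item \emph{Rates and flow pattern.} Our exponent is very small and has not been optimised. We identify the sinking region through the density of the surface water, and we do not describe the set where $w>0$.
\end{itemize}

\subsection{Overview}
Section \ref{s:prelim} fixes the setting. Section \ref{s:main} states the main results and deduces them from three propositions. These are proved in Sections \ref{s:balances}, \ref{s:modes} and \ref{s:escape}. Appendix \ref{app} contains the covering lemma.

\subsubsection*{Notation}
We write $\|\cdot\|_q$ for the $L^q$-norm in space and $\|\cdot\|=\|\cdot\|_2$. The subscripts $h$ and $z$ indicate horizontal and vertical components. Constants in $\lesssim$ may depend on $\rs$, on the constants in Assumption \ref{a:noise} and on the exponent $q$. They never depend on $\Ra$, $\eps$ or the stationary measure. A letter $C$ in an exponent always denotes an absolute constant.

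\section{Preliminaries and set-up}\label{s:prelim}

\subsection{Probabilistic set-up and stationary solutions}
Let $H^1_\diamond$ consist of the $H^1$-functions vanishing at $z=0$. Let $(e_j)$ be the trigonometric orthonormal basis of $L^2(\Dom)$ with $-\Delta e_j=\lambda_je_j$, $e_j|_{z=0}=0$ and $\partial_ze_j|_{z=1}=0$.

\begin{assumption}\label{a:noise}
We have $W=\sum_j\mathsf q_j\beta^je_j$ with independent standard Brownian motions $\beta^j$. For some integer $\sigma\ge2$,
\[
\lambda_j^{-\sigma}\lesssim\mathsf q_j\lesssim\lambda_j^{-2}.
\]
\end{assumption}

Then $W$ has continuous paths in $H^1_\diamond$, and $\sum_j\mathsf q_j^2\|e_j\|_\infty^2<\infty$. Since $\|u\|_\infty\lesssim\Ra\|\rho\|$, the usual Galerkin argument applies. For every $\rho(0)\in L^2$ and every continuous noise path in $H^1_\diamond$, it gives a unique weak solution in $C_tL^2\cap L^2_tH^1$, which depends continuously on these data. Hence \eqref{eq:HC}--\eqref{eq:BC} defines a Feller process on $L^2(\Dom)$.

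The first computation in Section \ref{s:balances} bounds $\E\|\rho(t)\|^2$ uniformly in time, and the energy inequality then bounds the time averages of $\E\|\nabla\rho\|^2$. So stationary measures exist, by the Krylov--Bogoliubov argument. A \emph{stationary solution} is a solution whose initial law is such a measure. We do not need uniqueness.

\subsection{Boundary-layer variables}\label{ss:scaled}
Put $\delta=\Ra^{-1/5}$. In \emph{boundary-layer variables}, lengths are measured in units of $\delta$, time in units of $\delta^4$ and velocities in units of $\delta^{-3}$. Keeping the same letters, we obtain on $D=\delta^{-1}\Dom$ the system
\begin{equation}\label{eq:scaled}
\dd\rho+(u\cdot\nabla\rho-\delta^2\Delta\rho)\,\dd t=\dd Y,\qquad u=G\rho,
\end{equation}
where $Y(t,\cdot)=\eps W(\delta^4t,\delta\,\cdot)$. To define $G$, let $V$ be the space of divergence-free fields in $H^1_0(D;\R^3)$, with $\langle\zeta,\eta\rangle_V=\int\nabla\zeta:\nabla\eta$. Then $G\theta\in V$ is determined by
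\[
\langle G\theta,\eta\rangle_V=\int_D\theta\,\eta_z\qquad\text{for all }\eta\in V.
\]

Let $\mathcal A$ be the Stokes operator on $D$, and let $P_\lambda$ be its spectral projection for the interval $[0,\lambda^2]$. We use the following estimates. They are the Poincar\'e, Sobolev and Agmon inequalities and the Stokes regularity estimates \cite{T01} on $\Dom$, after rescaling. In particular, their constants do not depend on $\delta$. For $\eta\in V$,
\begin{equation}\label{eq:sob}
\delta\|\eta\|+\|\eta\|_6\lesssim\|\eta\|_V,\qquad \|\eta\|_\infty^2\lesssim\|\eta\|_V\|\mathcal A\eta\|.
\end{equation}
If $v=G\theta$ has pressure $p$, and $2\le q<\infty$, then
\begin{equation}\label{eq:stokes}
\|\nabla^2v\|_q+\|\nabla p\|_q\lesssim\|\theta\|_q,\qquad
\|\nabla^2v\|^2\lesssim\|v\|_V\big(\|\nabla\theta\|+\delta\|\theta\|\big).
\end{equation}
Finally,
\begin{equation}\label{eq:bern}
\begin{gathered}
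\|P_\lambda\eta\|_\infty\lesssim\lambda^{1/2}\|\eta\|_V,\qquad \|\nabla P_\lambda\eta\|_\infty\lesssim\lambda^{3/2}\|\eta\|_V,\\
\|(1-P_\lambda)\eta\|\le\lambda^{-1}\|\eta\|_V,\qquad \|(1-P_\lambda)G\theta\|_V\le\lambda^{-1}\|\theta\|.
\end{gathered}
\end{equation}

Given $\rho_0\in H^1(D)$, let $u_0=G\rho_0$ have pressure $p_0\in H^2(D)$, so that $\nabla p_0=\rho_0e_z+\Delta u_0$. For $\zeta,\eta\in V$ we define
\begin{equation}\label{eq:H}
\Hf(\zeta,\eta)=\int\nabla p_0\cdot(\zeta\cdot\nabla\eta)
=\int\rho_0\,\zeta\cdot\nabla\eta_z+\int\Delta u_0\cdot(\zeta\cdot\nabla\eta).
\end{equation}
An integration by parts gives $\Hf(\zeta,\eta)=-\int\nabla^2p_0:\zeta\otimes\eta$. Hence $\Hf$ is symmetric.

\section{Statement of the main results and strategy}\label{s:main}

\subsection{Filling, sinking regions and dissipation}

\begin{theorem}[Filling of the basin and sharp dissipation]\label{t:main}
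There is an absolute constant $c>0$ with the following property. Let Assumption \ref{a:noise} hold, let $\Ra$ be sufficiently large, and suppose that
\[
\exp(-\Ra^{c})\le\eps\le\Ra^{-1/5}.
\]
Then every stationary solution of \eqref{eq:HC}--\eqref{eq:BC} satisfies
\begin{align}
\E\int_\Dom|\rho-\rho_+|&\lesssim\Ra^{-c},\label{eq:fill}\\
\bigg|\frac1{\Ra}\,\E\int_\Dom|\nabla u|^2-\Big(\rho_+-\int_{\T^2}\rs\Big)\bigg|&\lesssim\Ra^{-c}.\label{eq:diss}
\end{align}
\end{theorem}

We define the \emph{sinking region} of a stationary solution as
\[
\mathcal S=\Big\{x\in\T^2:\ \rs(x)\ge\E\int_\Dom\rho\Big\}.
\]
It is the part of the surface where the water is at least as dense as the basin.

\begin{corollary}[Small sinking regions and arbitrary initial data]\label{c:sinking}
Under the assumptions of Theorem \ref{t:main}, the following hold.
\begin{enumerate}[{\rm(1)}]
\item On $\mathcal S$ we have $\rho_+-\rs\lesssim\Ra^{-c}$. Hence $|\mathcal S|\to0$ if $\{\rs=\rho_+\}$ is a null set, and $|\mathcal S|\lesssim\Ra^{-c}$ if all global maxima of $\rs$ are nondegenerate.
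\item For every $\rho(0)\in L^2(\Dom)$,
\[
\limsup_{T\to\infty}\frac1T\int_0^T\E\|\rho(t)-\rho_+\|_1\,\dd t\lesssim\Ra^{-c}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Item (1) is immediate from \eqref{eq:fill}. For (2), the time-averaged laws are tight in $L^2$ and have bounded second moments. Their limit points are stationary, so \eqref{eq:fill} applies to them.
\end{proof}

\subsection{Outline and proof of Theorem \ref{t:main}}
For a stationary solution, in the original variables, set
\[
\re=\operatorname{dist}(\rho,[\rho_-,\rho_+]),\qquad g(z)=\rho_+-\E\int_{\T^2}\rho(x,z)\,\dd x .
\]

\begin{proposition}[Stationary balances]\label{p:balances}
Let $\Ra\ge1$, $\eps\le1$ and $2\le q<\infty$. Every stationary solution has the following properties, in the original variables.
\begin{enumerate}[{\rm(1)}]
\item\label{b:max} $\E\|\nabla\re\|^2\lesssim\eps^2$ and $\E\sup_{t\le1}\|\rho(t)\|_q^q\lesssim1$. In particular, $-g(z)\lesssim\eps$ for all $z$.
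\item\label{b:PY} $\E\|\nabla u\|^2=\Ra\,(g(0)-g(1))\lesssim\delta^{-5}$.
\item\label{b:Nu} $\E\|\nabla\rho\|^2\lesssim\delta^{-1-1/q}$.
\item\label{b:weight} There is an absolute constant $\alpha_0>0$ such that $\int_0^1\omega g'\le0$ for every smooth $\omega>0$ on $[0,1]$ with $\omega'(1)=0$ and $z|\omega'|+z^2|\omega''|\le\alpha_0\omega$.
\item\label{b:hor} If $b\in C_c^\infty(0,1)$ and $\chi\in C^\infty(\T^2)$ has integral one, then
\[
\E\Big|\int_\Dom b(z)(\chi(x)-1)\rho\Big|\lesssim\delta^{5/2}\|b\|_{H^2}\|\chi\|_{H^1}.
\]
\end{enumerate}
\end{proposition}

Next, fix a point where $\rs=\rho_+$. For large $M$, let $\chi$ be a fixed smooth bump function rescaled to a probability density on the disc of radius $1/M$ about that point. Thus $|\nabla^k\chi|\lesssim_k M^{2+k}$. Put
\[
R(z)=\int_{\T^2}\chi(x)\rho(x,z)\,\dd x,\qquad\text{so that}\qquad \rho_+-R(0)\lesssim M^{-1}.
\]
We call the state $\rho$ \emph{$M$-top-heavy} if $R(z)\le R(0)-M^{-1}$ for some $z\in[0,M^3\delta]$. All states are understood to have surface value $\rs$.

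In the next definition and the two propositions after it, we use boundary-layer variables and fix $6\le q<\infty$.

\begin{definition}[Unstable states and calm trajectories]\label{d:calm}
Let $A\ge1$. A state $\rho_0\in H^1(D)$ is \emph{$A$-bounded} if
\[
\|\rho_0\|_q+\|u_0\|_V+\delta\|\nabla\rho_0\|\le A.
\]
It is \emph{$A$-unstable} if it is $A$-bounded and there is a subspace $Z\subset C_c^\infty(D)$, of finite dimension $n\ge\delta^{-2}/A$, such that for all $\varphi\in Z$,
\begin{equation}\label{eq:Z}
\Hf(G\varphi,G\varphi)\ge A^{-1}\|G\varphi\|_V^2,\quad \|\varphi\|\le A\|G\varphi\|_V,\quad \|\Delta^\sigma\varphi\|\le\delta^{-2\sigma}\|\varphi\|.
\end{equation}
A solution of \eqref{eq:scaled} is \emph{$A$-calm} if, with $N=A^3$,
\[
\sup_{t\le N}\big(\|\rho(t)\|_q+\|Y(t)\|_{H^1}\big)\le A,\qquad
\int_0^N\big(\|u\|_V^2+\delta^2\|\nabla\rho\|^2\big)\,\dd t\le A^4.
\]
\end{definition}

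\begin{proposition}[Top-heavy states are unstable]\label{p:modes}
There is an absolute constant $C_1\ge20$ such that the following holds for each $c_1\in(0,1/C_1]$ and all small $\delta$. If $M=\delta^{-c_1}$, then every $M$-bounded and $M$-top-heavy state is $M^{C_1}$-unstable.
\end{proposition}

\begin{proposition}[Escape from unstable states]\label{p:escape}
There is an absolute constant $c_0\in(0,1/10)$ such that the following holds for all small $\delta$. Let $A=\delta^{-c_0}$ and $e^{-A}\le\eps\le1$. Then the solution of \eqref{eq:scaled} started at any $A$-unstable state is $A$-calm with probability at most $\exp(-\delta^{-2}/A)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
Set $c_1=c_0/C_1$, $M=\delta^{-c_1}$, $A=M^{C_1}$ and $q=6/c_1$. Thus $\delta^{-3/q}=M^{1/2}$. We shall take $c\le c_0/5$, so that $e^{-A}\le\eps\le\delta$.

\smallskip
\emph{Step 1: The event $\mathcal E$ that $\rho(0)$ is $M$-top-heavy has probability $\lesssim M^{-1}$.}
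In boundary-layer variables, Proposition \ref{p:balances} and Doob's inequality give
\begin{gather*}
\E\|u\|_V^2\lesssim1,\qquad \delta^2\,\E\|\nabla\rho\|^2\lesssim M^{1/2},\\
\E\sup_{t\le N}\|\rho(t)\|_q^2\lesssim M,\qquad \E\sup_{t\le N}\|Y(t)\|_{H^1}^2\lesssim\eps^2\delta N.
\end{gather*}
By Markov's inequality, outside an event of probability $\lesssim M^{-1}$ the state $\rho(0)$ is $M$-bounded and the solution is $A$-calm. Condition on $\rho(0)$ and apply Propositions \ref{p:modes} and \ref{p:escape}. This shows that the remaining part of $\mathcal E$ has probability at most $\exp(-\delta^{-2}/A)$.

\smallskip
\emph{Step 2: The density deficit is small just below the boundary layer.}
We return to the original variables. Fix a smooth nondecreasing $\vartheta$ with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. For $\alpha\in(0,1/4]$, define $m$ by
\[
\log m(z)=-\alpha\log M\cdot\Big[1-\vartheta\Big(\frac{\log(z/(M^2\delta))}{\log M}\Big)\Big].
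\]
Then $m$ increases from $M^{-\alpha}$ to $1$, and $m'$ is supported in $[M^2\delta,M^3\delta]$. Moreover, $z^k|m^{(k)}|\le C\alpha m$ for $k=1,2,3$. Hence $\|m'\|_{H^2}\lesssim(M^2\delta)^{-5/2}$, and Proposition \ref{p:balances}\eqref{b:hor} yields
\[
\int_0^1m'g\le\E\int_0^1m'(\rho_+-R)+O(M^{-3}).
\]
Outside $\mathcal E$ we have $\rho_+-R\lesssim M^{-1}$ on the support of $m'$. In any case, the trace inequality gives
\[
\rho_+-R(z)\le\rho_+-\rho_-+\|\chi\|_{L^2(\T^2)}\|\re(\cdot,z)\|_{L^2(\T^2)}\lesssim1+M\|\nabla\re\|.
\]
Since $m'\ge0$ and $\int m'\le1$, we conclude that
\begin{equation}\label{eq:mg}
\int_0^1m'g\lesssim M^{-1}+\P(\mathcal E)+M\eps\lesssim M^{-1}.
\end{equation}

\emph{Step 3: Passage to the whole basin.}
Let $\omega=m-\alpha(2z-z^2)$. Since $z\le m(z)$, we have $\omega\ge m/2$ and $z|\omega'|+z^2|\omega''|\le C\alpha\omega$. Also $\omega'(1)=0$. Fix the absolute constant $\alpha$ so small that Proposition \ref{p:balances}\eqref{b:weight} applies. Integrating by parts there and using \eqref{eq:mg}, we get
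\[
(1-\alpha)g(1)+2\alpha\int_0^1(1-z)g\le M^{-\alpha}g(0)+\int_0^1m'g\lesssim M^{-\alpha}.
\]
Because $-g\lesssim\eps$, both terms on the left are $O(M^{-\alpha})$. The bound on $g(1)$ and Proposition \ref{p:balances}\eqref{b:PY} give \eqref{eq:diss}.

Next, $|\rho_+-\rho|\le\rho_+-\rho+2\re$, so $\E\int_\Dom(1-z)|\rho_+-\rho|\lesssim M^{-\alpha}$. In the layer $1-z<M^{-\alpha/2}$ we use instead $|\rho_+-\rho|\le\rho_+-\rho_-+\re$. Altogether, $\E\|\rho_+-\rho\|_1\lesssim M^{-\alpha/2}$. This proves the theorem with $c=\alpha c_1/10$.
\end{proof}

\section{Stationary balances -- Proof of Proposition \ref{p:balances}}\label{s:balances}
This section uses the original variables.

\subsection{Maximum principle and mean flux}
Let $\Phi$ be a convex $C^2$ function that vanishes on $[\rho_-,\rho_+]$ and has bounded second derivative. In It\^o's formula for $\int\Phi(\rho)$ the transport and boundary terms vanish. Therefore
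\begin{equation}\label{eq:ito}
\dd\int\Phi(\rho)+\int\Phi''(\rho)|\nabla\rho|^2\,\dd t\le K_W\eps^2\int\Phi''(\rho)\,\dd t+\eps\,(\Phi'(\rho),\dd W),
\end{equation}
with $K_W=\frac12\sum_j\mathsf q_j^2\|e_j\|_\infty^2$. Let $\Phi$ approximate $\operatorname{dist}(\cdot,[\rho_-,\rho_+])^2$ and use the Poincar\'e inequality. For any initial datum, this gives $\E\|\re(t)\|^2\lesssim e^{-t}\|\re(0)\|^2+\eps^2$. Consequently, stationary solutions have finite second moments in $L^2$, and by the energy inequality also in $H^1$.

For a stationary solution, \eqref{eq:ito} now gives
\[
\E\int\Phi''(\rho)|\nabla\rho|^2\lesssim\eps^2\,\E\int\Phi''(\rho).
\]
The same choice of $\Phi$ yields $\E\|\nabla\re\|^2\lesssim\eps^2$, and hence $-g\lesssim\eps$ by the trace inequality. For $q>2$, take $\Phi''(\rho)=(\re\wedge L)^{q-2}$. The Poincar\'e inequality for $(\re\wedge L)^{q/2}$ and H\"older's inequality give $\E\|\re\|_q^q\lesssim\eps^q$ after $L\to\infty$. The bound on the supremum in time then follows from \eqref{eq:ito} and the Burkholder--Davis--Gundy inequality. This proves \eqref{b:max}.

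For smooth $\omega$, test the equation for $\rho$ with $\int_0^z\omega\in H^1_\diamond$ and take expectations. By stationarity,
\begin{equation}\label{eq:flux}
\E\int_\Dom\omega\,w\rho=-\int_0^1\omega g'.
\end{equation}
Since $\|\nabla u\|^2=\Ra\int w\rho$, the case $\omega=1$ is \eqref{b:PY}. This is the identity of \cite{PY02}.

\subsection{Localised energy balances}
Let $\Psi=\int_0^zu_h\,\dd z'$, so that $u=(\partial_z\Psi,-\nabla_h\cdot\Psi)$. For a smooth $f$ with $\nabla f=0$ at $z=1$, the field
\[
U^f=\big(\partial_z(f\Psi),-\nabla_h\cdot(f\Psi)\big)=fu+(\partial_zf\,\Psi,-\nabla_hf\cdot\Psi)
\]
is divergence free and lies in $H^1_0$. Testing the Stokes system with it gives
\begin{equation}\label{eq:local}
\Ra\int\rho\,(fw-\nabla_hf\cdot\Psi)=\int\nabla u:\nabla U^f.
\end{equation}

\begin{proof}[Proof of \eqref{b:Nu}]
Let $\tau=\rs(x)\chi_0(z/\delta)$, where $\chi_0\in C_c^\infty([0,1))$ and $\chi_0(0)=1$. It\^o's formula for $\|\rho-\tau\|^2$ and stationarity give
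\[
\E\|\nabla\rho\|^2=\E\int\nabla\rho\cdot\nabla\tau-\E\int\rho\,u\cdot\nabla\tau+O(\eps^2).
\]
Apply \eqref{eq:local} with $f=\partial_z\tau$:
\[
\int\rho\,u\cdot\nabla\tau=\delta^5\int\nabla u:\nabla U^f+\int\rho\,(u_h\cdot\nabla_h\tau+\nabla_hf\cdot\Psi).
\]
On the strip $\{z<\delta\}$, the $L^2$-norms of $u$, $\nabla\Psi$ and $\Psi/\delta$ are $\lesssim\delta\|\nabla u\|$. Hence $\|\nabla U^f\|\lesssim\delta^{-1}\|\nabla u\|$. The $L^2$-norm of $\rho$ on the strip is at most $\delta^{1/2-1/q}\|\rho\|_q$. As $\|\nabla\tau\|^2\lesssim\delta^{-1}$, we obtain
\[
\E\|\nabla\rho\|^2\lesssim\delta^{-1}+\delta^4\,\E\|\nabla u\|^2+\delta^{3/2-1/q}\,\E\big[\|\rho\|_q\|\nabla u\|\big].
\]
By \eqref{b:max} and \eqref{b:PY}, this is $\lesssim\delta^{-1-1/q}$.
\end{proof}

\begin{proof}[Proof of \eqref{b:weight}]
Let $\alpha_0\le1/2$ and $k\in\{1,2\}$, and let $F$ vanish to order $k$ at $0$. An integration by parts gives
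\[
(2k-1-\alpha_0)\int_0^1\omega F^2z^{-2k}\le2\int_0^1\omega|FF'|z^{1-2k}.
\]
Hence $\int\omega F^2z^{-2k}\le C\int\omega (F')^2z^{2-2k}$. We apply this with $k=1$ to $u$ and $\nabla_h\Psi$, and with $k=2$ to $\Psi$. Since
\[
|\nabla U^\omega-\omega\nabla u|\le C\alpha_0\,\omega\Big(\frac{|u|+|\nabla_h\Psi|}z+\frac{|\Psi|}{z^2}\Big),
\]
it follows from \eqref{eq:local} that $\Ra\int\omega w\rho\ge(1-C\alpha_0)\int\omega|\nabla u|^2$. This is nonnegative for small $\alpha_0$, and \eqref{eq:flux} gives the claim.
\end{proof}

\begin{proof}[Proof of \eqref{b:hor}]
Test the Stokes system with the divergence-free field
\[
U=\big(-b'\,\nabla_h\Delta_h^{-1}(\chi-1),\ b\,(\chi-1)\big).
\]
It satisfies $\|\nabla U\|\lesssim\|b\|_{H^2}\|\chi\|_{H^1}$. The claim follows from \eqref{b:PY}.
\end{proof}

\section{Unstable modes -- Proof of Proposition \ref{p:modes}}\label{s:modes}
This section uses boundary-layer variables. We take $C_1$ larger than all the absolute exponents $C$ that appear, so that $\delta M^C$ is negligible compared with $M^{-1}$.

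Put $\chi_\delta(x)=\delta^2\chi(\delta x)$, so that $R(z)=\int\chi_\delta\rho_0\,\dd x$. Since $\|\chi_\delta\|\lesssim\delta M$ and $\|\nabla\rho_0\|\le M/\delta$, we have
\[
|R(z)-R(z')|\lesssim M^2|z-z'|^{1/2}.
\]
By assumption, $R(z_1)\le R(0)-M^{-1}$ for some $z_1\le M^3$.

\smallskip
\emph{Step 1: Localised test fields.}
Let $\ell=M^{-8}$. On intervals of length $4\ell$ the oscillation of $R$ is $\lesssim M^{-2}$, so $z_1>4\ell$. Choose a smooth $b$ supported in $[\ell,z_1+\ell]$, equal to $1$ on $[2\ell,z_1]$ and monotone on the two remaining intervals, with $|b^{(k)}|\lesssim_k\ell^{-k}$. Then
\begin{equation}\label{eq:bR}
\int(b^2)'R\,\dd z\ge R(0)-R(z_1)-O(M^{-2})\ge\frac1{2M}.
\end{equation}
Fix a smooth function $\psi$ of $x$, compactly supported in the open disc of radius $1/2$, with $\|\Delta_h\psi\|_{L^2(\R^2)}=1$. For $a\in\delta^{-1}\T^2$, set
\[
\psi_a=\psi(x-a)b(z),\qquad \zeta_a=\nabla\partial_z\psi_a-(\Delta\psi_a)e_z,\qquad \varphi_a=\Delta^2\psi_a.
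\]
The field $\zeta_a$ is compactly supported and divergence free, and $-\Delta\zeta_a+\nabla\partial_z\Delta\psi_a=\varphi_ae_z$. Thus $\zeta_a=G\varphi_a$. Its vertical component is $\zeta_{a,z}=-\Delta_h\psi_a$. We also have $M^{-C}\le\|\zeta_a\|_V\le M^C$.

\smallskip
\emph{Step 2: Many of these fields are unstable.}
By \eqref{eq:H},
\[
X(a):=\Hf(\zeta_a,\zeta_a)=\int\rho_0\,\nabla\cdot(\zeta_a\zeta_{a,z})-\int\nabla u_0:\nabla(\zeta_a\cdot\nabla\zeta_a).
\]
The horizontal integral of $\nabla\cdot(\zeta_a\zeta_{a,z})$ equals $(b^2)'$. Since $|\nabla\chi_\delta|\lesssim\delta^3M^3$, it follows that
\[
\int\chi_\delta(a)\,\nabla\cdot(\zeta_a\zeta_{a,z})(x,z)\,\dd a=\chi_\delta(x)\,(b^2)'(z)+O(\delta^3M^C).
\]
Both sides are supported in $\Sigma=\{z<2M^3\}$, a set of volume $2M^3\delta^{-2}$. By H\"older's inequality,
\[
\|\rho_0\|_{L^1(\Sigma)}\lesssim\delta^{-2}M^C,\qquad \|\nabla u_0\|_{L^1(\Sigma)}\lesssim\delta^{-1}M^C.
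\]
Using also $\chi_\delta\lesssim\delta^2M^2$ and \eqref{eq:bR}, we find
\[
\int\chi_\delta(a)X(a)\,\dd a=\int(b^2)'R\,\dd z+O(\delta M^C)\ge\frac1{4M}.
\]
On the other hand, $\|\nabla p_0\|_q\lesssim M$ by \eqref{eq:stokes}, so $|X(a)|\le M^C$ for every $a$. Hence the set $\{X\ge1/(8M)\}$ has area at least $\delta^{-2}M^{-C}$. Let $I$ be a maximal $1$-separated subset of it. Then $\#I\ge\delta^{-2}M^{-C}$.

\smallskip
\emph{Step 3: Conclusion.}
Let $Z$ be the span of the $\varphi_a$, $a\in I$. The functions $\psi_a$ have disjoint supports. So, for $\varphi=\sum_a\mathsf c_a\varphi_a$,
\[
\Hf(G\varphi,G\varphi)=\sum_a\mathsf c_a^2X(a)\ge\frac{|\mathsf c|^2}{8M},\qquad M^{-C}|\mathsf c|\le\|G\varphi\|_V\le M^C|\mathsf c|.
\]
Moreover, $\|\varphi\|\le M^C|\mathsf c|$ and $\|\Delta^\sigma\varphi\|\lesssim M^{C+16\sigma}|\mathsf c|$. Finally, $\|\varphi\|\gtrsim\delta\|G\varphi\|_V$ by \eqref{eq:sob}. These bounds give \eqref{eq:Z} with $A=M^{C_1}$. \qed

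\section{Escape from unstable states -- Proof of Proposition \ref{p:escape}}\label{s:escape}
This section uses boundary-layer variables. Fix an $A$-unstable state $\rho_0$ and its space $Z$, of dimension $n$. Set
\[
N=A^3,\qquad\gamma=\frac1{4A},\qquad t_0=\delta^3,\qquad\Lambda=\delta^{-1/10},\qquad P=P_\Lambda.
\]
We write $a\pl b$ if $a\le A^Cb$ for all small $\delta$, where $C$ is absolute and independent of $c_0$. Constants depending on $q$, $\sigma$ or $\rs$, and factors $\log(1/\delta)$, are absorbed in this notation. We choose $c_0$ so small that each of the finitely many powers $A^C$ below is at most $\Lambda^{1/4}$.

\subsection{Bounds along calm trajectories}

\begin{lemma}\label{l:bounds}
We have $\|\Delta u_0\|\pl\delta^{-1/2}$. For $\zeta,\eta\in V$,
\begin{equation}\label{eq:Hbound}
|\Hf(\zeta,\eta)|\pl\delta^{-1}\|\zeta\|_V\|\eta\|_V,\qquad
|\Hf((1-P)\zeta,\eta)|\pl\Lambda^{-1/2}\|(1-P)\zeta\|_V\|\eta\|_V.
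\end{equation}
Every $A$-calm solution started at $\rho_0$ satisfies, for $t\le N$,
\begin{equation}\label{eq:calm}
\|\rho(t)-\rho_0\|\pl\delta^{-5/6},\qquad \|u(t)\|_V+\|u(t)\|_\infty\pl\delta^{-5/2}.
\end{equation}
\end{lemma}

\begin{proof}
As $|D|=\delta^{-3}$ and $q\ge6$, the bound $\|\rho\|_q\le A$ implies $\|\rho\|\pl\delta^{-3/2}$ and $\|\rho\|_6\pl\delta^{-1/2}$. Then \eqref{eq:sob} and \eqref{eq:stokes} give the bounds on $\Delta u_0$ and on $u(t)$.

Define $q^*\in(2,3]$ by $1/q+1/q^*=1/2$. Then
\[
|\Hf(\zeta,\eta)|\le\|\nabla p_0\|_q\|\zeta\|_{q^*}\|\eta\|_V,\qquad\|\nabla p_0\|_q\pl1.
\]
We get \eqref{eq:Hbound} by interpolating $\|\zeta\|_{q^*}$ between $L^2$ and $L^6$, with \eqref{eq:sob} and \eqref{eq:bern}.

Finally, $h=\rho-\rho_0-Y\in H^1_\diamond$ satisfies $h(0)=0$ and
\[
\frac12\frac{\dd}{\dd t}\|h\|^2\le\delta^2\|\nabla\rho\|\,\|\nabla h\|+\|h\|^{1/2}\|h\|_6^{1/2}\|u\|_6\|\nabla\rho\|.
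\]
We have $\|h\|_6\pl\delta^{-1/2}$ and $\int_0^N\|u\|_6\|\nabla\rho\|\,\dd t\pl\delta^{-1}$. The first term on the right has time integral $\pl1$. Therefore
\[
\sup_{t\le N}\|h\|^2\pl1+\delta^{-5/4}\sup_{t\le N}\|h\|^{1/2},
\]
which gives the first bound in \eqref{eq:calm}.
\end{proof}

\subsection{Reduction to a covering estimate}
For $\varphi\in Z$, consider the path $t\mapsto(t\wedge t_0)t_0^{-1}\varphi$. By Assumption \ref{a:noise} and \eqref{eq:Z}, it belongs to the Cameron--Martin space of $Y$, and its norm there satisfies
\[
|\varphi|_{\rm CM}^2\lesssim\eps^{-2}\delta^{-4}t_0^{-1}\,\delta^{3-4\sigma}\|\Delta^\sigma\varphi\|^2\le\eps^{-2}\delta^{-4-8\sigma}\|\varphi\|^2.
\]
Split off this $n$-dimensional subspace of the Cameron--Martin space. We obtain
\[
Y(t)=(t\wedge t_0)t_0^{-1}\xi+Y^\perp(t),
\]
where $\xi$ is a standard Gaussian vector in $(Z,|\cdot|_{\rm CM})$, independent of $Y^\perp$. In particular, for every ball $B\subset Z$ of $L^2$-radius $r$,
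\begin{equation}\label{eq:smallball}
\P(\xi\in B)\le(\eps^{-1}\delta^{-3-4\sigma}r)^n.
\end{equation}

Now fix the path $Y^\perp$, and let $(\rho^\xi,u^\xi)$ be the solution started at $\rho_0$ that corresponds to $\xi\in Z$. Let $\mathcal C\subset Z$ be the set of $\xi$ for which it is $A$-calm. On $\mathcal C$ we use the distance
\[
d(\xi,\xi')=\|\xi-\xi'\|+\delta^{-1}\sup_{t\le N}e^{-\gamma t}\|u^\xi(t)-u^{\xi'}(t)\|_\infty.
\]
By \eqref{eq:calm} and the bound on $Y(t_0)$, the diameter of $\mathcal C$ is at most $\delta^{-4}$.

\begin{lemma}[Halving the diameter]\label{l:halve}
Let $r\ge e^{-A^2/8}$. Every set $\mathcal K\subset\mathcal C$ of $d$-diameter at most $r$ is a union of at most $\exp(n/A^2)$ sets of $d$-diameter at most $r/2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:escape}]
Start from $r=\delta^{-4}$ and apply Lemma \ref{l:halve} repeatedly until $r<e^{-A^2/8}$. This takes at most $A^2$ steps. Hence $\mathcal C$ is covered by at most $e^n$ balls of $L^2$-radius $e^{-A^2/8}$. By \eqref{eq:smallball} and $\eps\ge e^{-A}$, each of them has probability at most $e^{-2n}$. Thus $\P(\xi\in\mathcal C)\le e^{-n}$ for every $Y^\perp$. Fubini's theorem finishes the proof.
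\end{proof}

\subsection{The covering -- Proof of Lemma \ref{l:halve}}
We subdivide $\mathcal K$ three times, each time by Lemma \ref{l:cover}. Time norms are taken over $(0,N)$. We put
\[
k(t)=t_0^{-1}e^{-\gamma t}\mathbf 1_{[0,t_0]}(t),\qquad K(t)=\int_t^\infty k .
\]
Note that $K(0)\in[1/2,1]$.

\smallskip
\emph{Step 1: The differences lie in the image of a Hilbert ball.}
Fix $\xi_1\in\mathcal K$ and write $u_1=u^{\xi_1}$. Let $\X=L^2((0,N)\times D)\times Z$, where $Z$ carries the $L^2$-norm. For $\g=(F,\varphi)\in\X$, let $\theta[\g]$ solve
\begin{equation}\label{eq:theta}
\partial_t\theta+\gamma\theta+u_1\cdot\nabla\theta-\delta^2\Delta\theta=F+k\varphi,\qquad\theta(0)=0,
\end{equation}
with the homogeneous Dirichlet condition at the surface and the Neumann condition at the bottom. The map $\g\mapsto\theta[\g]$ is linear. Since $u_1$ is divergence free,
\begin{equation}\label{eq:energy}
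\|\theta[\g]\|_{L^\infty_tL^2}+\delta\|\nabla\theta[\g]\|_{L^2_tL^2}\pl\|\g\|_\X.
\end{equation}
For $\xi\in\mathcal K$, set $\theta_\xi=e^{-\gamma t}(\rho^\xi-\rho^{\xi_1})$ and $v_\xi=G\theta_\xi$. Subtracting the two equations shows that
\[
\theta_\xi=\theta[\g_\xi],\qquad \g_\xi=(-v_\xi\cdot\nabla\rho^\xi,\ \xi-\xi_1).
\]
By the definition of $d$ we have $|v_\xi|\le\delta r$ everywhere. By calmness, $\|\nabla\rho^\xi\|_{L^2_tL^2}\pl\delta^{-1}$. Therefore
\begin{equation}\label{eq:ball}
\|\g_\xi\|_\X\pl r\qquad\text{for all }\xi\in\mathcal K.
\end{equation}

\emph{Step 2: High frequencies.}
Consider $\Phi\g=(1-P)G\theta[\g]$. By \eqref{eq:sob}, \eqref{eq:bern} and \eqref{eq:energy},
\[
\|\Phi\g\|_{L^\infty_{t,x}}\pl\Lambda^{-1/2}\|\g\|_\X,\qquad \|\mathcal A\Phi\g\|_{L^\infty_tL^2}\pl\|\g\|_\X.
\]
From \eqref{eq:theta} and \eqref{eq:calm} we also get $\|\partial_t\Phi\g\|_{L^2_tV}\pl\delta^{-3}\|\g\|_\X$. By the inequalities of Agmon and Morrey, the space-time $C^{1/4}$-seminorm of $\Phi\g$ is then at most $\delta^{-4}\|\g\|_\X$.

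So Lemma \ref{l:cover}(2) and \eqref{eq:ball} split $\mathcal K$ into $e^{n_1}$ pieces, with $n_1\pl\Lambda^{-1}\delta^{-2}$, on each of which
\begin{equation}\label{eq:high}
\|(1-P)(v_\xi-v_{\xi'})\|_{L^\infty_{t,x}}\le\delta r/8.
\end{equation}

\emph{Step 3: The equation for the low frequencies.}
Let $y_\xi=Pv_\xi$. Let $L$ be the symmetric operator on $PV$ associated with the form $\Hf-\gamma\langle\cdot,\cdot\rangle_V$. Decompose $u_1=u^\flat+u^\sharp$, where $u^\flat=P_{\Lambda^{-2}}u_1$. By \eqref{eq:bern} and calmness,
\begin{equation}\label{eq:split}
\|u^\flat\|_{L^2_tL^\infty}\pl\Lambda^{-1},\qquad\|u^\sharp\|_{L^2_tL^2}\pl\Lambda^2.
\end{equation}
Test \eqref{eq:theta} with $\eta_z$, for $\eta\in PV$, and use \eqref{eq:H}. This gives
\begin{equation}\label{eq:y}
y_\xi'=Ly_\xi+kPG(\xi-\xi_1)+S\g_\xi+f_\xi,\qquad y_\xi(0)=0.
\end{equation}
Here $S:\X\to L^2(0,N;PV)$ is the linear map defined by
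\[
\langle S\g,\eta\rangle_V=\int\theta[\g]\,u^\sharp\cdot\nabla\eta_z,
\]
and the remainder $f_\xi$ is given by
\begin{align*}
\langle f_\xi,\eta\rangle_V={}&\int(\theta_\xi u^\flat-\delta^2\nabla\theta_\xi)\cdot\nabla\eta_z+\int(\rho^\xi-\rho_0)\,v_\xi\cdot\nabla\eta_z\\
&-\int\Delta u_0\cdot(v_\xi\cdot\nabla\eta)+\Hf((1-P)v_\xi,\eta).
\end{align*}
For the first integral we use \eqref{eq:energy}, \eqref{eq:ball} and \eqref{eq:split}. For the second and third we use $|v_\xi|\le\delta r$ and Lemma \ref{l:bounds}. For the last term we use \eqref{eq:Hbound} and \eqref{eq:bern}. The result is
\begin{equation}\label{eq:f}
\|f_\xi\|_{L^2_tV}\pl\big(\Lambda^{-1}+\delta+\delta^{1/6}+\delta^{1/2}+\Lambda^{-3/2}\big)r\pl\Lambda^{-1}r.
\end{equation}

The term $S\g_\xi$ need not be small, but $S$ is Hilbert--Schmidt. Let $(\eta_j)$ be a $V$-orthonormal basis of $PV$. By \eqref{eq:bern}, $\sum_j|\nabla\eta_j|^2\lesssim\Lambda^3$ pointwise. By \eqref{eq:energy}, the functional $\g\mapsto\langle S\g(t),\eta_j\rangle_V$ has norm $\pl\|u^\sharp(t)\cdot\nabla\eta_j\|$. Hence
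\[
\|S\|_{\rm HS}^2\pl\int_0^N\sum_j\|u^\sharp\cdot\nabla\eta_j\|^2\,\dd t\pl\Lambda^7.
\]
By Lemma \ref{l:cover}(1), each piece from Step 2 splits into $e^{n_2}$ pieces, with $n_2\pl\Lambda^9$, on each of which
\begin{equation}\label{eq:S}
\|S\g_\xi-S\g_{\xi'}\|_{L^2_tV}\le\Lambda^{-1}r.
\end{equation}

\emph{Step 4: Instability controls the initial difference.}
Let $\xi,\xi'$ lie in one piece from Step 3. Put $y=y_\xi-y_{\xi'}$ and $\zeta=G(\xi-\xi')$. By \eqref{eq:y}--\eqref{eq:S},
\[
y'=Ly+kP\zeta+f,\qquad y(0)=0,\qquad\|f\|_{L^2_tV}\pl\Lambda^{-1}r.
\]
The function $\tilde y=y+KP\zeta$ satisfies
\[
\tilde y'-L\tilde y=f-KLP\zeta,\qquad\tilde y(0)=K(0)P\zeta,\qquad\tilde y(N)=y(N).
\]
Since $L$ is symmetric,
\[
\int_0^N\|\tilde y'-L\tilde y\|_V^2\,\dd t=\int_0^N\big(\|\tilde y'\|_V^2+\|L\tilde y\|_V^2\big)\,\dd t-\Big[\langle L\tilde y,\tilde y\rangle_V\Big]_0^N.
\]
Consequently,
\begin{equation}\label{eq:AN}
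\begin{aligned}
\|\tilde y'\|_{L^2_tV}^2&+K(0)^2\langle LP\zeta,P\zeta\rangle_V\\
&\le2\|f\|_{L^2_tV}^2+2t_0\|L\|^2\|\zeta\|_V^2+\|L\|\,\|y(N)\|_V^2.
\end{aligned}
\end{equation}
By symmetry, $\Hf(\zeta,\zeta)-\Hf(P\zeta,P\zeta)=\Hf((1-P)\zeta,\zeta+P\zeta)$. Thus \eqref{eq:Z} and \eqref{eq:Hbound} give
\[
\langle LP\zeta,P\zeta\rangle_V\ge\big(A^{-1}-A^C\Lambda^{-1/2}-\gamma\big)\|\zeta\|_V^2\ge\frac1{2A}\|\zeta\|_V^2.
\]
Next, $\|L\|\pl\delta^{-1}$. So $t_0\|L\|^2\pl\delta$, and the second term on the right of \eqref{eq:AN} is absorbed by the left-hand side.

For the last term in \eqref{eq:AN}, recall that $\gamma N=A^2/4$ and $r\ge e^{-A^2/8}$. By \eqref{eq:calm},
\[
\|L\|\,\|y(N)\|_V^2\pl\delta^{-6}e^{-A^2/2}\le\Lambda^{-2}r^2.
\]
Using also the second inequality in \eqref{eq:Z}, we conclude that
\begin{equation}\label{eq:gain}
\|\xi-\xi'\|+\|\zeta\|_V+\|\tilde y'\|_{L^2_tV}\pl\Lambda^{-1}r.
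\end{equation}
In particular, $\|\xi-\xi'\|\le r/4$.

\smallskip
\emph{Step 5: Low frequencies and conclusion.}
Fix $\xi'$ in a piece from Step 3, and let $\xi$ range over that piece. We have $y=\Phi_1(\tilde y',P\zeta)$, where $\Phi_1$ is defined on the Hilbert space $L^2(0,N;PV)\times PV$ by
\[
\Phi_1(F,\eta)(t)=\int_0^tF(s)\,\dd s+(K(0)-K(t))\,\eta.
\]
By \eqref{eq:bern}, the norm of $\Phi_1$ into $L^\infty_{t,x}$ is $\pl\Lambda^{1/2}$, and its norm into $C^{1/4}$ is at most $\delta^{-4}$. By \eqref{eq:gain}, the arguments $(\tilde y',P\zeta)$ lie in a ball of radius $\pl\Lambda^{-1}r$. So Lemma \ref{l:cover}(2) splits the piece into $e^{n_3}$ sets, with
\[
n_3\pl\frac{\Lambda\,(\Lambda^{-1}r)^2}{(\delta r)^2}=\Lambda^{-1}\delta^{-2},
\]
on each of which the functions $Pv_\xi$ differ by at most $\delta r/8$ in $L^\infty_{t,x}$.

Together with \eqref{eq:high} and Step 4, this shows that each final set has $d$-diameter at most $r/2$. Since $\Lambda^{10}=\delta^{-1}$, we have $n_1+n_2+n_3\pl\Lambda^{-1}\delta^{-2}$. By the choice of $c_0$, this sum is at most $\delta^{-2}/A^3\le n/A^2$. \qed

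\appendix

\section{Covering the image of a Hilbert ball}\label{app}
We use the dual Sudakov inequality of Pajor and Tomczak-Jaegermann \cite{PT86}; see also \cite[Section 3.3]{LT91}. It states the following. Let $|\cdot|$ be a seminorm on $\R^d$ and let $\Gamma$ be a standard Gaussian vector. Then, for every $a>0$, the Euclidean unit ball can be covered by at most
\[
\exp\big(C+C(\E|\Gamma|/a)^2\big)
\]
balls of $|\cdot|$-radius $a$, where $C$ is absolute.

\begin{lemma}\label{l:cover}
Let $B$ be a ball of radius $\varrho$ in a Hilbert space $\X$, and let $a>0$.
\begin{enumerate}[{\rm(1)}]
\item Let $S$ be a Hilbert--Schmidt operator on $\X$ with values in a Hilbert space. Then $B$ is a union of at most
\[
\exp\big(C+C\varrho^2\|S\|_{\rm HS}^2a^{-2}\big)
\]
sets whose images under $S$ have diameter at most $a$.
\item Let $\delta\le1/2$, $N\le\delta^{-1}$ and $a\ge\delta^2\varrho$. Let $\Phi:\X\to C([0,N]\times\overline D;\R^3)$ be linear, with $\|\Phi\g\|_\infty\le\kappa\|\g\|_\X$ and $[\Phi\g]_{C^{1/4}}\le\delta^{-4}\|\g\|_\X$. Then $B$ is a union of at most
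\[
\exp\big(C+C\varrho^2\kappa^2a^{-2}\log(1/\delta)\big)
\]
sets whose images under $\Phi$ have diameter at most $a$ in the supremum norm.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Approximating $S$ in operator norm, we may assume that it has finite rank. Apply the inequality on $(\ker S)^\perp$ to the seminorm $|\g|=\|S\g\|$, for which $\E|\Gamma|\le\|S\|_{\rm HS}$.

(2) Choose a grid in $[0,N]\times\overline D$ of mesh $\delta^{40}$; it has at most $\delta^{-C}$ points. Let $|\g|$ be the maximum of $|\Phi\g|$ over the grid. By the H\"older bound, $\|\Phi\g\|_\infty\le|\g|+a/2$ whenever $\|\g\|_\X\le2\varrho$. The seminorm $|\cdot|$ involves at most $\delta^{-C}$ functionals, each of norm at most $\kappa$. On their span we therefore have $\E|\Gamma|\le C\kappa\sqrt{\log(1/\delta)}$, and the inequality applies again.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN63} S. Agmon and L. Nirenberg, \emph{Properties of solutions of ordinary differential equations in Banach space}, Comm. Pure Appl. Math. 16 (1963), 121--239.

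\bibitem{CHL08} S. Chiu-Webster, E. J. Hinch and J. R. Lister, \emph{Very viscous horizontal convection}, J. Fluid Mech. 611 (2008), 395--426.

\bibitem{D10} P. G. Daniels, \emph{On the boundary-layer structure of high-Prandtl-number horizontal convection}, J. Fluid Mech. 652 (2010), 299--331.

\bibitem{DC96} C. R. Doering and P. Constantin, \emph{Variational bounds on energy dissipation in incompressible flows. III. Convection}, Phys. Rev. E 53 (1996), 5957--5981.

\bibitem{DOR06} C. R. Doering, F. Otto and M. G. Reznikoff, \emph{Bounds on vertical heat transport for infinite-Prandtl-number Rayleigh--B\'enard convection}, J. Fluid Mech. 560 (2006), 229--241.

\bibitem{FGR19} J. F\"oldes, N. Glatt-Holtz and G. Richards, \emph{Large Prandtl number asymptotics in randomly forced turbulent convection}, NoDEA Nonlinear Differential Equations Appl. 26 (2019).

\bibitem{FP26} J. F\"oldes and J. H. Park, \emph{A lower bound on the Nusselt number in stochastically forced Rayleigh--B\'enard convection}, arXiv:2611.32984 (2026).

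\bibitem{HG08} G. O. Hughes and R. W. Griffiths, \emph{Horizontal convection}, Annu. Rev. Fluid Mech. 40 (2008), 185--208.

\bibitem{LT91} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{MP76} J. Mallet-Paret, \emph{Negatively invariant sets of compact maps and an extension of a theorem of Cartwright}, J. Differential Equations 22 (1976), 331--348.

\bibitem{MS99} J. Marotzke and J. R. Scott, \emph{Convective mixing and the thermohaline circulation}, J. Phys. Oceanogr. 29 (1999), 2962--2970.

\bibitem{MW98} W. Munk and C. Wunsch, \emph{Abyssal recipes II: energetics of tidal and wind mixing}, Deep-Sea Res. I 45 (1998), 1977--2010.

\bibitem{PT86} A. Pajor and N. Tomczak-Jaegermann, \emph{Subspaces of small codimension of finite-dimensional Banach spaces}, Proc. Amer. Math. Soc. 97 (1986), 637--642.

\bibitem{PY02} F. Paparella and W. R. Young, \emph{Horizontal convection is non-turbulent}, J. Fluid Mech. 466 (2002), 205--214.

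\bibitem{P90} R. Pemantle, \emph{Nonconvergence to unstable points in urn models and stochastic approximations}, Ann. Probab. 18 (1990), 698--712.

\bibitem{RBLY20} C. B. Rocha, T. Bossy, S. G. Llewellyn Smith and W. R. Young, \emph{Improved bounds on horizontal convection}, J. Fluid Mech. 883 (2020), A41.

\bibitem{RCLY20} C. B. Rocha, N. C. Constantinou, S. G. Llewellyn Smith and W. R. Young, \emph{The Nusselt numbers of horizontal convection}, J. Fluid Mech. 894 (2020), A24.

\bibitem{R65} H. T. Rossby, \emph{On thermal convection driven by non-uniform heating from below: an experimental study}, Deep-Sea Res. 12 (1965), 9--16.

\bibitem{SKB04} J. H. Siggers, R. R. Kerswell and N. J. Balmforth, \emph{Bounds on horizontal convection}, J. Fluid Mech. 517 (2004), 55--70.

\bibitem{S62} H. Stommel, \emph{On the smallness of sinking regions in the ocean}, Proc. Natl. Acad. Sci. USA 48 (1962), 766--772.

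\bibitem{T01} R. Temam, \emph{Navier--Stokes Equations: Theory and Numerical Analysis}, AMS Chelsea, 2001.

\end{thebibliography}

\end{document}
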